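\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cF}{\mathcal F}
\newcommand{\HH}{\mathbb H}

\title{Uniqueness of the Gibbs Measure for the\\ Triangular Ising Antiferromagnet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Ising antiferromagnet on the triangular lattice has exactly one Gibbs measure at every positive temperature, and that boundary conditions are forgotten exponentially fast. The same holds for all bounded couplings, of arbitrary signs, which can be deformed to zero without closing the spectral gap of a Kasteleyn operator. We write the spin system as a vertex model on the hexagonal lattice and transform it, by a holographic reduction, into dimers with signed weights. No correlation inequality is used.
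\end{abstract}

\section{Introduction}

The \textbf{triangular lattice} has sites $\mathbb Z^2$, two sites being adjacent if they differ by $\pm e_1$, $\pm e_2$ or $\pm(e_1-e_2)$. Given real \textbf{couplings} $J_{xy}$ on its edges, the \textbf{Ising model} gives a configuration of spins $\sigma_x=\pm1$ the weight $\exp\sum J_{xy}\sigma_x\sigma_y$. The inverse temperature is absorbed in $J$. Let $\mu_L^\eta$ be the resulting probability measure on $\Lambda_L=[-L,L]^2\cap\mathbb Z^2$ when the spins outside are fixed to a \textbf{boundary condition} $\eta$. A \textbf{Gibbs measure} is a measure on $\{\pm1\}^{\mathbb Z^2}$ which has these conditional distributions for all $L$.

The \textbf{antiferromagnet}, in which all couplings equal one negative number, is the standard example of a frustrated system. Wannier \cite{wan} and Houtappel \cite{hou} computed its free energy in 1950 and found no singularity at positive temperature. Stephenson \cite{ste} computed correlations. One therefore expects a single Gibbs measure at every positive temperature. However, the exact solution describes one particular state, and the free energy does not see a boundary condition, which changes the partition function only by a factor $e^{O(L)}$. At zero temperature the ground states are described by lozenge tilings, and boundary conditions do affect the bulk.

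For ferromagnets, correlation inequalities lead from the exact solution to uniqueness, and the critical point of a periodic planar model is read off from a characteristic polynomial \cite{cdc,licrit}. These inequalities fail under frustration. Newman's comparison with the ferromagnet \cite{new} gives uniqueness for the antiferromagnet when $|J|<\frac14\log3$. In the same range, Crawford, Glazman, Harel and Peled \cite{cghp} proved that there are macroscopic domain walls. To our knowledge, uniqueness at low temperature has remained open. We prove it here.

Our starting point is the \textbf{generalized holographic reduction} of Li \cite{li}, which extends Valiant's \cite{val}. A change of basis on each edge turns a vertex model on the hexagonal lattice into dimers on the Fisher graph \cite{fis}, and local statistics are then given by the inverse Kasteleyn matrix. The limit theorems of \cite{li} concern periodic boundary conditions and positive dimer weights. We need arbitrary boundary conditions and negative dimer weights. We also use the reduction backwards, to bound the inverse Kasteleyn matrix by partition functions of positive spin models with \textbf{vortices}, see Section 3. Vortices are the disorder operators of Kadanoff and Ceva \cite{kc}, and this bound is a form of the known identity ``fermion $=$ spin $\times$ disorder'' \cite{kc,cck}. Disorder operators were used in a physical analysis of frustrated planar models by Read and Ludwig \cite{rl}.

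The new step is to show that a pair of vortices changes the partition function of $\Lambda_L$ by at most $e^{o(L)}$, \emph{whatever the boundary condition}, see Section 5. We first treat a reference model, in which the couplings fade slowly to zero far away. A counting argument then shows that, under any boundary condition, there is a corridor along which a vortex can be moved at small cost. The factor $e^{o(L)}$ is beaten by the exponential decay of the inverse Kasteleyn operator, see Section 6.

Write $\|\cdot\|_\Lambda$ for the total variation distance between marginals on $\Lambda$. We say that $J$ is \textbf{exponentially mixing} if there are $\theta,c,C>0$ such that
\begin{equation}\label{mix}
\|\mu_L^\eta-\mu_L^{\eta'}\|_{\Lambda_{\theta L}}\le Ce^{-cL}\qquad\text{for all }L,\eta,\eta'.
\end{equation}
This implies that there is exactly one Gibbs measure, with no assumption of translation invariance. Our results are the following.

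\begin{theorem}\label{thm1}
Let the couplings in the three lattice directions be $J_1,J_2,J_3\in\mathbb R$. Assume that each of the four numbers
\[
e^{J_1+J_2+J_3},\quad e^{J_1-J_2-J_3},\quad e^{-J_1+J_2-J_3},\quad e^{-J_1-J_2+J_3}
\]
is less than the sum of the other three. Then $J$ is exponentially mixing, and so is every coupling field close enough to $J$ in the supremum norm. In particular, the triangular antiferromagnet has a unique Gibbs measure at every positive temperature.
\end{theorem}

The hypothesis describes the whole region above the critical temperature of the solution in \cite{hou}. For the isotropic ferromagnet it reads $J<\frac14\log3$. Theorem \ref{thm1} follows from a criterion in terms of the Kasteleyn operator $K(J)$ of Section 2.

\begin{theorem}\label{thm2}
Let $J$ be a bounded coupling field. Assume that $J$ can be joined to $0$ by a path, continuous in the supremum norm, along which the Kasteleyn operator is invertible on $\ell^2$. Then $J$ is exponentially mixing. For periodic $J$, it suffices that the characteristic polynomial of $\beta J$ has no zero on the unit torus for $0\le\beta\le1$.
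\end{theorem}

Couplings may vanish, so Theorem \ref{thm2} also applies to the square, hexagonal and kagome lattices, with any pattern of signs.

\section{Background}

\subsection{Ising Model and Vertex Model}

Call each site a \textbf{white vertex} and each triangle $\{x,x+e_1,x+e_2\}$ a \textbf{black vertex}. Joining each black vertex to its three sites gives a hexagonal lattice $\HH$. Its faces correspond to the other triangles. Black vertices and faces are located at the centroids of their triangles, and distances are measured in the maximum norm.

A \textbf{signature} is a function $r:\{\pm1\}^3\to[0,\infty)$ with mean one and $r(-s)=r(s)$. It has the form
\begin{equation}\label{sig}
r(s)=1+t_1s_2s_3+t_2s_3s_1+t_3s_1s_2 .
\end{equation}
The strictly positive signatures are exactly the normalized Boltzmann weights of three real couplings on a triangle. Each edge of the triangular lattice lies in exactly one black vertex, so a coupling field amounts to a positive signature at each black vertex.

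A \textbf{model} consists of a signature $r_b$ at each black vertex and a sign $\varepsilon_e=\pm1$ on each edge of $\HH$. Signs equal $+1$ unless we say otherwise. The model is \textbf{finite} if all but finitely many signatures and signs equal $1$. Its partition function is then
\[
Z=\mathbb E\prod_b r_b\big((\varepsilon_{bx}\sigma_x)_{x\in b}\big),
\]
where $\mathbb E$ averages over independent uniform spins. If $Z>0$, we write $\langle\cdot\rangle$ for expectation under the normalized weights.

A \textbf{vortex} is a face of $\HH$ around which the product of the signs is $-1$. The vortices of a finite model form a set $V$ of even size. Reversing the signs along a dual path from $f$ to $f'$ replaces $V$ by $V+f+f'$, where $+$ denotes symmetric difference. Two finite sign fields with the same vortices differ by reversals of all three signs at finitely many vertices. At a black vertex such a reversal changes nothing, and at a white vertex it is the substitution $\sigma_x\to-\sigma_x$. Hence, for given signatures, $Z=Z(V)$ depends on the signs only through $V$.

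Call a signature \textbf{soft} if its values lie in $[C_0^{-1},C_0]$, for a constant $C_0$ fixed in Section 5. We often use the following \textbf{finite energy} property. If two finite models differ only in the signatures or signs at $m$ black vertices, and these are soft in both models, then the weights of any configuration differ by a factor at most $C_0^{2m}$. So do the partition functions.

Let $\Lambda$ be a square box of sites. Let $B(\Lambda)$ be the set of black vertices meeting $\Lambda$, and $\cF(\Lambda)$ the set of faces adjacent to them. Any $f,f'\in\cF(\Lambda)$ are joined by a dual path of length $O(1+|f-f'|)$ which crosses only edges at $B(\Lambda)$. We always realize vortex sets $V\subset\cF(\Lambda)$ by such paths. The \textbf{ring} $\partial\Lambda$ consists of the black vertices outside $B(\Lambda)$ within distance $10$ of $\Lambda$. It is connected through shared sites, and it covers every outer neighbor of $\Lambda$.

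The \textbf{pinned model} $(\Lambda,\eta)$ has the signatures of $J$ on $B(\Lambda)$, the signature $4\cdot\one\{s=\pm\eta|_b\}$ at each $b\in\partial\Lambda$, and the signature $1$ elsewhere. The spins of the ring are then $\eta$ or $-\eta$, with equal probability. Its partition function $Z_\Lambda^\eta(V)$, $V\subset\cF(\Lambda)$, is positive. Up to a factor independent of $V$, it is the usual partition function in $\Lambda$ with boundary condition $\eta$ and the given signs.

\subsection{Perfect Matching}

The \textbf{Fisher graph} $F$ is obtained by replacing every vertex of $\HH$ with a triangle. Each edge $e$ of $\HH$ becomes a connecting edge, whose endpoints are the white and the black \textbf{terminal} of $e$. Every vertex of $F$ is a terminal, and we locate it at its vertex of $\HH$. Give weight $1$ to the edges of white triangles and weight $\varepsilon_e$ to the connecting edge $e$. In a black triangle, the edge opposite to the $i$th terminal has the weight $t_i$ of \eqref{sig}.

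Orient all triangles clockwise and all connecting edges from white to black. Every face then has three clockwise edges. The \textbf{Kasteleyn operator} $K$ is the antisymmetric matrix with $K(u,v)$ equal to the weight of $uv$ when this edge points from $u$ to $v$, and with zero entries for non-adjacent pairs. We write $K(J)$ for the operator of a coupling field $J$.

We use two facts of Kasteleyn \cite{kas}. A simple cycle has an odd number of clockwise edges if and only if it encloses an even number of vertices. Two matchings which differ along one cycle enter a Pfaffian with the same sign if and only if this cycle has an odd number of clockwise edges.

Let $F_\Lambda$ be the set of terminals of the edges at the sites of $\Lambda$. For a finite model and a large box $\Lambda$, the operator $K$ is the direct sum of a block on $F_\Lambda$ and copies of one invertible $6\times6$ block, one for each remaining site. A cycle in $F_\Lambda$ encloses only vertices of $F_\Lambda$. Pfaffians and determinants below refer to the block on $F_\Lambda$.

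\subsection{Inverse Operators}

If $\|K^{-1}\|\le A$ on $\ell^2(F)$, then
\begin{equation}\label{ct}
|K^{-1}(u,v)|\le 2A\,e^{-c|u-v|},
\end{equation}
with $c>0$ depending only on $A$. This is the Combes--Thomas estimate \cite{ct}: conjugating $K$ by the function $e^{c\min(|\cdot-v|,M)}$ changes it by $O(c)$ in norm, uniformly in $M$.

\begin{lemma}\label{compare}
Let $K,R$ be invertible Kasteleyn operators whose rows indexed by a set $U$ agree. Let $\partial U$ be the set of endpoints of the edges of $F$ leaving $U$. Then, for $u\in U$ and any $v$,
\[
\big|K^{-1}(u,v)-\one_U(v)R^{-1}(u,v)\big|\le 3\sum_{z\in\partial U}|R^{-1}(u,z)|\;\max_{z\in\partial U}|K^{-1}(z,v)| .
\]
\end{lemma}
\begin{proof}
Let $\chi$ be multiplication by $\one_U$. Since $\chi K=\chi R$, we have $R^{-1}\chi-\chi K^{-1}=R^{-1}(\chi R-R\chi)K^{-1}$. The commutator is supported on the edges leaving $U$. All weights have modulus at most $1$, and $F$ has degree three.
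\end{proof}

\section{Holographic Reduction}

For an edge $e=bx$ of $\HH$, let $s_e$ be an additional uniform spin, the one seen by $b$. Then
\begin{equation}\label{holant}
Z=\mathbb E\prod_b r_b\big((s_e)_{e\ni b}\big)\prod_{e=bx}(1+\varepsilon_e\sigma_xs_e).
\end{equation}
Expanding the last product is the base change to $\{1,\sigma_x\}$ at the white end of $e$ and to $\{1,\varepsilon_es_e\}$ at its black end. In these bases, vortices become mere signs on the connecting edges.

\begin{lemma}\label{reduction}
For a finite model, $Z=|\operatorname{Pf}K|$. If $Z>0$, then $K$ is invertible on $\ell^2$, and any other finite model, with data $Z',K'$, satisfies
\begin{equation}\label{ratio}
(Z'/Z)^2=\det\big(I+(K'-K)K^{-1}\big).
\end{equation}
\end{lemma}
\begin{proof}
Declare the connecting edge $e$ occupied if the term $1$ is chosen in \eqref{holant}. Let $S$ be the set of unoccupied edges at a vertex. Averaging over the spins at this vertex gives $1$ if $S$ is empty and $0$ if $|S|$ is odd. If $|S|=2$ it gives $1$ at a white vertex and the corresponding $t_i$ at a black vertex. In all cases this is the total weight of the matchings of $S$ inside the triangle. The signs on unoccupied edges and those on occupied edges have the same product, up to the constant $\prod_e\varepsilon_e$. Hence $\pm Z$ is the weighted sum of the perfect matchings of $F_\Lambda$. By Kasteleyn's facts this sum is $\pm\operatorname{Pf}K$. Squaring gives \eqref{ratio}.
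\end{proof}

The dimer weights may be negative. The next lemma recovers positivity by undoing the base change.

\begin{lemma}\label{inverse}
Consider a finite model with vortex set $V$ and $Z(V)>0$. Let $e=bx$ and $e'=b'y$ be edges of $\HH$.

\emph{(a)} If $u$ is a terminal of $e$ and $v$ is a terminal of $e'$, then
\[
|K^{-1}(u,v)|\le\max_{f,f'}\frac{Z(V+f+f')}{Z(V)},
\]
where $f$ ranges over the two faces adjacent to $e$, and $f'$ over those adjacent to $e'$.

\emph{(b)} Let $e\ne e'$, and fix such faces $f,f'$. Let $\hat K$ be the operator obtained by reversing the signs along a dual path from $f$ to $f'$. If $Z(V+f+f')>0$, then
\[
|\langle\sigma_x\sigma_y\rangle|\le\frac{Z(V+f+f')}{Z(V)}\sum_{u,v}|\hat K^{-1}(u,v)|,
\]
where $u$ ranges over the two terminals of $e$, and $v$ over those of $e'$.
\end{lemma}
\begin{proof}
Let $u\neq v$, and fix a dual path $\gamma$ from $f$ to $f'$. The number $Z(V)|K^{-1}(u,v)|$ is the modulus of the Pfaffian of $K$ with $u,v$ deleted. Two matchings of $F_\Lambda\setminus\{u,v\}$ differ along disjoint cycles. Such a cycle encloses an odd number of vertices exactly when it separates $u$ from $v$, that is, when it crosses $\gamma$ an odd number of times. So this Pfaffian is, up to sign, the weighted sum of the matchings of $F_\Lambda\setminus\{u,v\}$ with the signs along $\gamma$ reversed.

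As in Lemma \ref{reduction}, this sum is given, up to sign, by a modification of \eqref{holant}. The factor $1+\varepsilon_e\sigma_xs_e$ is replaced by $s_e$ if only the white terminal of $e$ is deleted, by $\sigma_x$ if only the black one is, and by $1$ if both are. The same holds at $e'$. Put $D_\pm=1\pm\varepsilon_e\sigma_xs_e$. Then
\[
s_e=\tf\varepsilon_e\sigma_x(D_+-D_-),\qquad\sigma_x=\tf\sigma_x(D_++D_-),\qquad1=\tf(D_++D_-).
\]
Replacing $D_+$ by $D_-$ reverses the sign of $e$, which moves the end of $\gamma$ to the other face adjacent to $e$. Thus the Pfaffian is an average of sums of the form $\sum_\sigma(\pm1)\cdot(\text{weight of }\sigma)$, in models with vortex sets $V+f+f'$. The weights are nonnegative, and (a) follows.

For (b), apply the same description to $\hat K$. The signs along $\gamma$ are then reversed twice. Since $\sigma_xD_+=\sigma_x+\varepsilon_es_e$, the number $Z(V)\langle\sigma_x\sigma_y\rangle$ is a signed sum of the four Pfaffians of $\hat K$ with $u,v$ deleted.
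\end{proof}

\section{Characteristic Polynomial}

If $J$ is periodic, the Fourier transform decomposes $K(J)$ into finite matrices $K(z,w)$, $|z|=|w|=1$. The \textbf{characteristic polynomial} is $P(z,w)=\det K(z,w)$. By compactness of the torus, $K(J)$ is invertible on $\ell^2$ whenever $P$ has no zero there.

Suppose now that all black vertices have the same signature \eqref{sig}. Let $\Omega(t)$ be the antisymmetric $3\times3$ matrix with $\Omega_{23}=t_1$, $\Omega_{31}=t_2$, $\Omega_{12}=t_3$. Let $D$ be diagonal with entries $(z_1,z_2,z_3)=(1,z,w)$. Then
\[
P=\det\begin{pmatrix}\Omega(1,1,1)&D\\-D^{-1}&\Omega(t)\end{pmatrix}=\det\big(I+\Omega(1,1,1)\,D\,\Omega(t)\,D^{-1}\big).
\]
For singular $3\times3$ matrices, $\det(I+XY)=1+\tr XY+\tr(\adj Y\adj X)$. Also $\adj\Omega(t)=tt^{\mathsf T}$. On the torus this gives the polynomial of \cite[Section 4]{li},
\[
P=1+\sum_it_i^2+2(t_1t_2-t_3)\operatorname{Re}\frac{z_1}{z_2}+2(t_2t_3-t_1)\operatorname{Re}\frac{z_2}{z_3}+2(t_3t_1-t_2)\operatorname{Re}\frac{z_3}{z_1}.
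\]
The next computation follows \cite[Theorem 4.4]{li}.

\begin{lemma}\label{octa}
If $|t_1|+|t_2|+|t_3|<1$, then $P>0$ on the unit torus.
\end{lemma}
\begin{proof}
Put $z_1/z_2=e^{i\psi}$. Then $P=M+2\operatorname{Re}(\bar z_3\xi)$, where
\[
M=|t_1+t_2e^{i\psi}|^2+|1-t_3e^{i\psi}|^2>0,\qquad\xi=(t_3t_1-t_2)z_1+(t_2t_3-t_1)z_2 .
\]
With $N=1+t_3^2-t_1^2-t_2^2$, expansion gives
\[
M^2-4|\xi|^2=\big(N-2(t_1t_2+t_3)\cos\psi\big)^2+16t_1t_2t_3\sin^2\psi .
\]
The hypothesis gives $(1-|t_3|)^2>(|t_1|+|t_2|)^2$, that is, $N>2|t_1t_2|+2|t_3|$. So the right side is positive if $t_1t_2t_3\ge0$. If $t_1t_2t_3<0$, it is positive because, by the Cauchy--Schwarz inequality,
\[
2(t_1t_2+t_3)\cos\psi+4\sqrt{-t_1t_2t_3}\,|\sin\psi|\le2|t_1t_2-t_3|<N .
\]
Hence $P\ge M-2|\xi|>0$.
\end{proof}

\section{Cost of Vortices}

From now on $J$ satisfies the hypothesis of Theorem \ref{thm2}. The bounded coupling fields with invertible operator form an open set. We may therefore join $J^0=0$ to $J^1=J$ by a polygonal path $J^\tau$, $0\le\tau\le1$, with $\|K(J^\tau)^{-1}\|\le A$. Let $r_b^\tau$ be the signatures of $J^\tau$. They are uniformly Lipschitz in $\tau$, and we choose $C_0\ge3$ so that they are all soft. The constants $C,c>0$ depend only on this path and may change from line to line.

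\subsection{Fading Couplings}

A \textbf{profile} is a function $\phi$ from the black vertices to $[0,1]$. It defines the signatures $r_b^{\phi(b)}$.

\begin{lemma}\label{gap}
There is a constant $\lambda$ with the following property. Consider a sign field with vortex set $V$, and a profile such that
\[
|\phi(b)-\phi(b')|\le|b-b'|/\lambda,\qquad\phi(b)\le\dist(b,V)/\lambda .
\]
Then the Kasteleyn operator of this model satisfies $\|K^{-1}\|\le4A$.
\end{lemma}
\begin{proof}
Let $d\ge10$. Let $\chi_j$ be the translates by $d\mathbb Z^2$ of the function equal to $\cos\frac{\pi x_1}{2d}\cos\frac{\pi x_2}{2d}$ on $[-d,d]^2$ and to zero elsewhere. For $g\in\ell^2(F)$ we have
\[
\sum_j\|\chi_jg\|^2=\|g\|^2,\qquad\sum_j\|(K\chi_j-\chi_jK)g\|^2\le Cd^{-2}\|g\|^2 .
\]
Consider the square of side $4d$ concentric with the support of $\chi_j$. Suppose first that it contains no vortex. Near the support of $\chi_j$, the signs can then be removed by conjugating $K$ with a diagonal $\pm1$ matrix which is constant on each triangle. After this, $K$ differs there from some $K(J^\tau)$ by at most $Cd/\lambda$. Suppose next that the square contains a vortex. Then $\phi\le Cd/\lambda$ on it. So $K$ differs there by at most $Cd/\lambda$ from an operator whose black triangles have zero weights. Whatever its signs, that operator is conjugate to $K(0)$ by a diagonal $\pm1$ matrix.

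In both cases $\|\chi_jg\|\le2A\|K\chi_jg\|$, once $\lambda/d$ is large. Summing over $j$,
\[
\|g\|^2\le8A^2\|Kg\|^2+CA^2d^{-2}\|g\|^2 .
\]
Choose $d$ so that $CA^2d^{-2}\le\frac12$, and then choose $\lambda$. Since $iK$ is self-adjoint, the lemma follows.
\end{proof}

Let $c_0$ be the rate in \eqref{ct} for the operators of Lemma \ref{gap}.

\begin{definition}
The \textbf{reference model} at scale $L$ has the profile
\[
\phi_L(b)=\max\big\{0,\,1-\dist(b,[-L-2,L+2]^2)/\lambda\big\}.
\]
We write $\rho_L$ for its measure, $R_L$ for its operator, and $Z_L(V)$ for its partition function with vortices $V$. We also put $\phi_{L,V}=\min\{\phi_L,\dist(\cdot,V)/\lambda\}$.
\end{definition}

The reference model is finite and has the couplings $J$ on $B(\Lambda_L)$. Lemma \ref{gap} applies to $R_L$.

\begin{lemma}\label{refvortex}
For all $L$ and all even sets $V$ of faces, $C^{-|V|}\le Z_L(V)/Z_L(\emptyset)\le C^{|V|}$.
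\end{lemma}
\begin{proof}
The profiles $\phi_L$ and $\phi_{L,V}$ differ at $O(|V|)$ black vertices. By finite energy, it suffices to prove the estimate for $\phi_{L,V}$. Consider the profile $\tau\phi_{L,V}$, $0\le\tau\le1$. Let $K_V$ and $K_\emptyset$ be its operators with and without the vortices, and let $h(\tau)$ be the logarithm of the ratio of the two partition functions. Then $h$ is Lipschitz and $h(0)=0$. By Lemma \ref{reduction}, for almost every $\tau$,
\[
h'(\tau)=\tfrac12\tr\big((K_V^{-1}-K_\emptyset^{-1})\dot K\big).
\]
Here $\dot K$ is the common derivative of the two operators. It has bounded entries and is supported on black triangles.

Lemma \ref{gap} applies to both operators. Let $u,v$ be terminals of a black vertex $b$ at distance $d$ from $V$. Within distance $d/2$ of $b$, the signs of $K_V$ can be removed by a conjugation which is constant on triangles. This does not change $K_V^{-1}(u,v)$. Lemma \ref{compare} and \eqref{ct} now give $|K_V^{-1}(u,v)-K_\emptyset^{-1}(u,v)|\le Ce^{-cd}$. Therefore $|h'|\le C\sum_be^{-c\dist(b,V)}\le C|V|$.
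\end{proof}

\subsection{Good and Bad Tiles}

Fix a large integer $\ell$. Deleting the sites with a coordinate divisible by $\ell$ cuts $\mathbb Z^2$ into boxes. Such a box $Q$ is a \textbf{tile} if all black vertices of $B(Q)$ are contained in $\Lambda_L$. No black vertex meets two tiles, so the tiles are conditionally independent given the spins outside them. For $f,f'\in\cF(Q)$ put
\[
X_Q(f,f')=Z_Q^\sigma(f+f')/Z_Q^\sigma(\emptyset).
\]
This is a function of the spins at the outer neighbors of $Q$. It is the conditional expectation of the factor by which the weight changes when the signs along a path from $f$ to $f'$ are reversed. Call $Q$ \textbf{bad} if $X_Q(f,f')>e^{\sqrt\ell}$ for some $f,f'$, and \textbf{good} otherwise.

\begin{lemma}\label{bad}
Under $\rho_L$, the probability that $m$ given tiles are all bad is at most $p^m$, where $p=C\ell^4e^{-\sqrt\ell}$.
\end{lemma}
\begin{proof}
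For any choice of faces $f_i,f_i'\in\cF(Q_i)$, conditional independence and Lemma \ref{refvortex} give
\[
\rho_L\Big(\prod_{i=1}^mX_{Q_i}(f_i,f_i')\Big)=\frac{Z_L(f_1+f_1'+\dots+f_m+f_m')}{Z_L(\emptyset)}\le C^m .
\]
Apply Markov's inequality and sum over the at most $(C\ell^4)^m$ choices.
\end{proof}

Goodness is an upper bound on the ratios $X_Q$. The determinant structure converts it into a lower bound.

\begin{lemma}\label{good}
If $\ell$ is large enough and $Q$ is good, then $X_Q(f,f')\ge e^{-C\ell^{2/3}}$ for all $f,f'\in\cF(Q)$.
\end{lemma}
\begin{proof}
By finite energy we may assume that $f,f'$ are at distance at least $\ell^{2/3}$ from the complement of $Q$. Join them by a dual path of length $O(\ell)$ which keeps this distance, up to a constant. Reversing the signs along the path adds to the Kasteleyn operator a matrix $W$, supported on a set $S$ of $O(\ell)$ terminals.

Let $G$ be the inverse operator of the pinned model $(Q,\sigma)$, and let $H=R_L^{-1}$. Since $Q$ is good, Lemma \ref{inverse}(a) gives $|G(u,v)|\le e^{\sqrt\ell}$ for all terminals $u,v$ of edges at $B(Q)$. By Lemma \ref{compare} with $U=F_Q$, and by \eqref{ct},
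\[
|G(u,v)-H(u,v)|\le C\ell\,e^{\sqrt\ell-c_0\ell^{2/3}},\qquad u,v\in S .
\]
Put $\hat H=(R_L+W)^{-1}$. By Lemmas \ref{inverse}(a) and \ref{refvortex}, all entries of $\hat H$ are bounded by $C$. Since $(I+WH)^{-1}=I-W\hat H$, formula \eqref{ratio} gives
\[
X_Q(f,f')^2=\det(I+WH)\,\det\big(I+(I-W\hat H)W(G-H)\big),
\]
where all matrices may be restricted to $S\times S$. The first factor is $(Z_L(f+f')/Z_L(\emptyset))^2\ge C^{-1}$. The second is at least $\frac12$ for large $\ell$, because the matrix added to $I$ has size $O(\ell)$ and entries $O(\ell^3e^{\sqrt\ell-c_0\ell^{2/3}})$.
\end{proof}

\subsection{Arbitrary Boundary Conditions}

\begin{proposition}\label{cost}
For every $\alpha>0$ there is $L_0$ such that, for all $L\ge L_0$, all $\eta$, and all even sets $V\subset\cF(\Lambda_L)$ with $|V|\le4$,
\[
e^{-\alpha L}\le Z^\eta_{\Lambda_L}(V)/Z^\eta_{\Lambda_L}(\emptyset)\le e^{\alpha L}.
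\]
\end{proposition}
\begin{proof}
Write $Z=Z^\eta_{\Lambda_L}$. Call two faces of $\cF(\Lambda_L)$ aligned if their ordinates, or their abscissae, differ by at most $10$. Let $0<\delta<1$. We claim that for large $L$, all even $V\subset\cF(\Lambda_L)$ with $|V|\le4$, and all aligned $f,f'$,
\begin{equation}\label{step}
Z(V+f+f')\ge e^{-C\delta L}Z(V),
\end{equation}
with $C$ independent of $\delta$. This suffices. Indeed, any $V$ as in the statement is reached from $\emptyset$ by adding at most four aligned pairs, through sets of size at most four, and \eqref{step} applies to each step in both directions.

We treat faces with nearly equal ordinates, $f$ being to the left of $f'$. The other case is the same, with columns in place of rows. Choose $\ell$ so large that Lemma \ref{good} holds, $\ell^{-1/3}\le\delta$, and $2p^{\delta^2}\le e^{-1}$. Let $n$ be the number of tiles, which is of order $L^2/\ell^2$. By Lemma \ref{bad},
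\[
\rho_L(\text{at least $\delta^2n$ tiles are bad})\le2^np^{\delta^2n}\le e^{-n}.
\]

Realize $V$ by reversing the signs of $O(L)$ edges. Let $\nu$ be the measure on $\Lambda_L$ with these signs and boundary condition $\eta$. The marginal of $\rho_L$ on $\Lambda_L$ is a mixture of the measures $\mu_L^{\eta'}$, so finite energy gives $\nu\le e^{CL}\rho_L$ on $\Lambda_L$. Hence, for large $L$, with $\nu$-probability at least $\frac12$ fewer than $\delta^2n$ tiles are bad. Call $Q$ \textbf{defective} if it is bad or if some edge at $B(Q)$ has a reversed sign. The second alternative concerns $O(L)$ tiles, which is fewer than $\delta^2n$ for large $L$. So with $\nu$-probability at least $\frac12$ there are at most $2\delta^2n$ defective tiles.

At least $\delta L/(2\ell)$ rows of tiles lie within distance $\delta L$ of $f$. On the event above, one of them has at most $C\delta L/\ell$ defective tiles. There are at most $2L$ rows. Therefore some fixed row within distance $\delta L$ of $f$ has at most $C\delta L/\ell$ defective tiles with $\nu$-probability at least $1/(4L)$.

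Let $Q_1,\dots,Q_m$ be consecutive tiles of this row, running from the abscissa of $f$ to that of $f'$, up to errors $O(\ell)$. Let $f_i,f_i'\in\cF(Q_i)$ be faces at the middle of the left and right sides of $Q_i$. Put $V'=f_1+f_1'+\dots+f_m+f_m'$. We have $m\le CL/\ell$ and $|f_i'-f_{i+1}|\le C$, while $|f-f_1|$ and $|f'-f_m'|$ are at most $\delta L+C\ell$. By finite energy,
\[
Z(V+f+f')\ge e^{-C(\delta L+\ell+L/\ell)}\,Z(V+V').
\]
Now condition on the spins outside the tiles. The ratio $Z(V+V')/Z(V)$ is the $\nu$-expectation of a product of $m$ positive factors, one for each $Q_i$. If $Q_i$ is not defective, its factor is $X_{Q_i}(f_i,f_i')\ge e^{-C\ell^{2/3}}$, by Lemma \ref{good}. In any case the factor is at least $e^{-C\ell}$, by finite energy. Hence
\[
\frac{Z(V+V')}{Z(V)}\ge\frac1{4L}\exp\Big(-C\ell^{2/3}\,\frac L\ell-C\ell\,\frac{\delta L}\ell\Big).
\]
Since $\ell^{-1/3}\le\delta$, the last two displays give \eqref{step} for large $L$.
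\end{proof}

\section{Asymptotic Behavior}

\noindent\textbf{Proof of Theorem \ref{thm2}.}
The assertion about periodic couplings follows from the first one and the beginning of Section 4. To prove the first, apply Proposition \ref{cost} with $\alpha=c_0/50$. Let $0<\theta\le\frac14$ and let $L$ be large. Put $S=\partial\Lambda_{\theta L}$ and $m=|S|$, so that $m\le C(\theta L+1)$. The constants $C$ below do not depend on $\theta$. By the Markov property, it suffices to compare the laws of the spins on the sites covered by $S$. These sites lie in $\Lambda_{L/3}$. Fix one of them, $x$.

\smallskip
\emph{Reduction to modified models.} Let $\zeta$ be a configuration on these sites. Since $S$ is connected,
\[
\one\{\sigma=\zeta\}=\frac{1+\zeta_x\sigma_x}2\prod_{b\in S}\one\{\sigma|_b=\pm\zeta|_b\}.
\]
The function $r_b^\zeta(s)=\frac12+2\cdot\one\{s=\pm\zeta|_b\}$ is a soft signature, and
\[
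\one\{\sigma|_b=\pm\zeta|_b\}=\frac{r_b(\zeta|_b)}4\cdot\frac{2r_b^\zeta(\sigma|_b)-1}{r_b(\sigma|_b)} .
\]
Let $Z$ be the partition function of the pinned model $(\Lambda_L,\eta)$. A prime refers to a model obtained from it by replacing each $r_b$, $b\in S$, with $r_b^\zeta$ or with $1$. Let $y$ be an outer neighbor of $\Lambda_L$. Expanding the product shows that $\mu_L^\eta(\sigma=\zeta)$ is a linear combination of the $2^{m+1}$ quantities
\[
\frac{Z'}Z\qquad\text{and}\qquad\frac{Z'}Z\,\eta_y\langle\sigma_x\sigma_y\rangle' .
\]
The coefficients are at most $C^m$ and do not depend on $\eta$. Also $Z'/Z\le C^m$.

\smallskip
\emph{The ratios $Z'/Z$.} Let $G$ be the inverse operator of the pinned model, and $H=R_L^{-1}$. By Lemma \ref{inverse}(a) and Proposition \ref{cost}, the entries of $G$ between terminals of edges at $B(\Lambda_L)$ are at most $e^{\alpha L}$. By Lemma \ref{compare} with $U=F_{\Lambda_L}$,
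\[
|G(u,v)-H(u,v)|\le CL\,e^{\alpha L-c_0L/2}
\]
for the $3m$ terminals $u,v$ of the black vertices in $S$. By \eqref{ratio}, $(Z'/Z)^2=\det(I+WG)$, where $W$ is supported on these terminals, has bounded norm, and does not depend on $\eta$. As $\|H\|\le4A$, we get
\[
|\det(I+WG)-\det(I+WH)|\le C^me^{-c_0L/4}.
\]
The second determinant does not depend on $\eta$. So the values of $Z'/Z$ for two boundary conditions differ by at most $C^me^{-c_0L/8}$.

\smallskip
\emph{The correlations $\langle\sigma_x\sigma_y\rangle'$.} Let $e$ be an edge at $x$, and let $e'$ join $y$ to a black vertex of $B(\Lambda_L)$. Let $f,f'$ be faces adjacent to $e,e'$, joined by a dual path $\gamma$ which crosses only edges at $B(\Lambda_L)$. Let $\hat K$ be the operator of the primed model with the signs along $\gamma$ reversed. Let $u$ and $v$ be terminals of $e$ and $e'$. Finite energy, Proposition \ref{cost} and Lemma \ref{inverse}(a) give
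\begin{equation}\label{apriori}
\frac{Z'(f+f')}{Z'(\emptyset)}\le C^me^{\alpha L},\qquad|\hat K^{-1}(z,v)|\le C^me^{2\alpha L},
\end{equation}
for all terminals $z$ of edges at $B(\Lambda_L)$.

We compare $\hat K$ with two operators which also have the signs along $\gamma$ reversed. The first, $K_0$, has the profile $\phi_{L,\{f,f'\}}$. Lemma \ref{gap} applies to it, so $K_0^{-1}$ decays at rate $c_0$. The second, $K_1$, is obtained from $K_0$ by using the signatures of the primed model on $B(\Lambda_{L/2})$. The difference $K_1-K_0$ is supported on the triangles of $S$ and on those within distance $\lambda$ of $f$. These carry $O(m)$ terminals $w$, all in $[-L/3,L/3]^2$ and within distance $Cm$ of $x$. The model of $K_1$ is finite and all its signatures are soft. So Lemma \ref{inverse}(a) and finite energy give $|K_1^{-1}(u,w)|\le C^m$ for these terminals. The identity
\[
K_1^{-1}=K_0^{-1}-K_1^{-1}(K_1-K_0)K_0^{-1}
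\]
then shows that $|K_1^{-1}(u,z)|\le C^me^{-c_0L/8}$ whenever $|z|\ge L/2-3$.

The rows of $\hat K$ and $K_1$ agree on $U=F_{\Lambda_{L/2}}$, and $v\notin U$. Lemma \ref{compare} and \eqref{apriori} give $|\hat K^{-1}(u,v)|\le C^mL\,e^{2\alpha L-c_0L/8}$. By Lemma \ref{inverse}(b) and \eqref{apriori},
\[
|\langle\sigma_x\sigma_y\rangle'|\le C^mL\,e^{3\alpha L-c_0L/8}\le C^me^{-c_0L/16}.
\]

\smallskip
\emph{Conclusion.} There are at most $8^m$ configurations $\zeta$. Combining the three steps,
\[
\|\mu_L^\eta-\mu_L^{\eta'}\|_{\Lambda_{\theta L}}\le C^{\theta L+1}e^{-c_0L/16}.
\]
Choose $\theta$ with $C^\theta\le e^{c_0/32}$. This proves \eqref{mix} for large $L$, and hence for all $L$ after increasing the constant. \hfill$\Box$

\bigskip
\noindent\textbf{Proof of Theorem \ref{thm1}.}
The four numbers in the statement are proportional to the four values
\[
1+t_1+t_2+t_3,\quad1+t_1-t_2-t_3,\quad1-t_1+t_2-t_3,\quad1-t_1-t_2+t_3
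\]
of the common signature \eqref{sig}. These values are positive and sum to $4$. The hypothesis says that they all lie in $(0,2)$, which is equivalent to $|t_1|+|t_2|+|t_3|<1$. The signatures with parameters $\tau t$, $0\le\tau\le1$, are positive and satisfy the same inequality. They define a continuous path of couplings from $0$ to $J$. By Lemma \ref{octa}, the Kasteleyn operator is invertible along this path, so Theorem \ref{thm2} applies. Invertibility is an open condition, so the path can be prolonged to any coupling field close enough to $J$.

For the antiferromagnet with coupling $J<0$, the four numbers are $e^{3J},e^{-J},e^{-J},e^{-J}$. Each is less than the sum of the other three. \hfill$\Box$

\bigskip
Our argument needs the spectral gap, so it does not reach the critical surface, the ordered phases or zero temperature. It also says nothing about the decay of influence along the boundary of a box.

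\medskip
\noindent\textbf{Question:} Does the hypothesis of Theorem \ref{thm2} imply strong spatial mixing on squares?

\end{document}
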